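\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}

\begin{document}
\title{Almost all simplicial polytopes are asymmetric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{52B05, 05A16, 52B15}
\keywords{Simplicial polytopes, automorphisms, asymptotic enumeration, bistellar flips.}

\begin{abstract}
We consider the combinatorial types of simplicial $d$-polytopes with $n$ vertices, where $d\ge4$ is fixed and $n$ is large. We prove that the proportion of types with a nontrivial automorphism is at most $\exp(-n^c)$ for some $c=c(d)>0$. This extends Tutte's theorem on simplicial $3$-polytopes to all higher dimensions. It follows that the number of labelled types is asymptotically $n!$ times the number of unlabelled types, and that almost all simple polytopes have asymmetric graphs.
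\end{abstract}

\maketitle

\section{Introduction}

Counting the combinatorial types of convex polytopes is one of the oldest problems in discrete geometry, see \cite[Section 13.6]{Gr}. A basic question about any such enumeration is whether the symmetric objects can be neglected. If they can, then labelled and unlabelled counting are equivalent, and so are the two corresponding notions of a random object. For graphs this question was settled by Erd\H os and R\'enyi \cite{ERe}.

For polytopes the answer is known in dimension three. Tutte \cite{Tu} proved that almost all simplicial $3$-polytopes are asymmetric, and Bender and Wormald \cite{BW} proved the same for general $3$-polytopes. These results rest on Steinitz's theorem, which turns the problem into one about planar maps. To our knowledge the question has remained open in higher dimensions. There the number of types grows faster than exponentially, and no asymptotic formula for it is known.

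In this paper we answer the question for simplicial polytopes in every fixed dimension $d\ge4$. We deform each symmetric polytope into many other polytopes, in such a way that the broken symmetry reveals what was changed. If the symmetry moves many vertices, we deform at those vertices. If it moves few, then these few vertices meet every facet, and the deformations have to be found elsewhere. We show that the polytopes for which they cannot be found are superexponentially rare.

Section \ref{Sres} fixes the notation, reviews earlier work and states the results. They are proved in Section \ref{Spf}.

\section{Definitions and main results}\label{Sres}

Fix $d\ge4$ and let $m=\lfloor d/2\rfloor$. A \emph{configuration} is a sequence $x=(x_1,\dots,x_n)$ of points that affinely span $\R^d$. A \emph{facet} of $x$ is the set of labels of the points lying on a facet of the convex hull. If the hull is a simplicial polytope and all $n$ points are vertices, then the set $P$ of facets is called a \emph{type}, and $x$ \emph{realizes} $P$. We let $\Gamma_n$ be the set of types on $[n]=\{1,\dots,n\}$, and $u_n$ the number of types up to relabelling.

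The \emph{faces} of $P$ are the subsets of its facets, and the \emph{ridges} are the faces of size $d-1$. Each ridge lies in exactly two facets, which are said to be \emph{adjacent}. An \emph{automorphism} of $P$ is a permutation $\pi$ of $[n]$ with $\pi P=P$. We call $P$ \emph{symmetric} if it has an automorphism other than the identity, and \emph{asymmetric} otherwise.

\begin{remark}\label{Rflag}
The adjacency graph on the facets is connected, so an automorphism is determined by its restriction to one facet. Hence a type has at most $n^d$ automorphisms, and every facet contains a vertex moved by a given nontrivial automorphism. There may be only two moved vertices, as in a bipyramid.
\end{remark}

The best published bounds that we know for the number of types are
\begin{equation}\label{known}
 n^{(d-2-o(1))n}\le|\Gamma_n|\le n^{(d^2+o(1))n}.
\end{equation}
The upper bound is due to Goodman and Pollack \cite{GP}, and was extended to general polytopes by Alon \cite{Al}. The lower bound is due to Padrol, Philippe and Santos \cite{PPS}, following Shemer \cite{Sh} and Padrol \cite{Pa}.

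Two natural approaches to asymmetry are not available for $d\ge4$. One cannot count symmetric types by counting symmetric configurations, since a combinatorial automorphism need not be induced by an affine symmetry of any realization \cite{BEK}. Moreover, the general method of Richmond and Wormald \cite{RW} for maps relies on the presence of many copies of a fixed submap, and the proofs of this use exponential growth. Our main result is the following.

\begin{theorem}\label{Tmain}
For every $d\ge4$ there is $c>0$ such that the following holds for all large $n$. The proportion of symmetric types is at most $\exp(-n^c)$, both among the labelled and among the unlabelled simplicial $d$-polytopes with $n$ vertices. In particular,
\begin{equation}\label{ratio}
 u_n=\bigl(1+O(e^{-n^c})\bigr)\frac{|\Gamma_n|}{n!}.
\end{equation}
\end{theorem}

The proof requires a better lower bound than the one in \eqref{known}. The next estimate is enough, and we have not tried to optimize it.

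\begin{theorem}\label{Tlow}
As $n\to\infty$, $|\Gamma_n|\ge n^{(d(m-1)+1-o(1))n}$.
\end{theorem}

\begin{remark}
By polarity, Theorem \ref{Tmain} holds also for simple $d$-polytopes with $n$ facets. Every automorphism of the graph of a simple polytope extends to its face lattice \cite{BM,Ka}. Thus the graph of almost every simple $d$-polytope is asymmetric.
\end{remark}

\begin{remark}
The proof uses that a simplicial polytope can be perturbed freely. We do not settle the corresponding question for the class of all $d$-polytopes.
\end{remark}

\section{Proofs of the theorems}\label{Spf}

Throughout, $n$ is large, all constants depend on $d$ only, and
\[
 \eps=\frac1{2d(2d+3)}.
\]
We use the beneath--beyond description of a convex hull \cite[Section 5.2]{Gr}, and the upper bound theorem \cite{McM}, by which a $j$-polytope with at most $n$ vertices has $O(n^{\lfloor j/2\rfloor})$ facets. We also use pulling triangulations of polytopes and of fans of pointed cones \cite{DRS}. Such a triangulation has no new vertices, depends only on the face lattice and an ordering of the vertices, and has at most as many maximal simplices as there are maximal chains of faces.

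Write $\hat x_i=(x_i,1)\in\R^{d+1}$. For a set $C$ of $d+1$ labels, let $D_C(x)=\det(\hat x_i)_{i\in C}$, and let $\partial C$ be the set of $d$-subsets of $C$. We call $C$ a \emph{flip} of $P$ if it has a partition $C=A\cup B$ into nonempty sets such that $B$ is not a face and the facets containing $A$ are exactly the sets $C\setminus\{y\}$, $y\in B$. Then $|B|\ge2$. These facets are the \emph{old} facets of the flip, and the sets $C\setminus\{y\}$, $y\in A$, are the \emph{new} ones. Performing the flip changes $P$ to the symmetric difference $P\sd\partial C$.

The flip is \emph{proper} if $|A|\ge2$. Otherwise $A=\{z\}$, where $z$ is a \emph{stacked} vertex, i.e.\ one that lies in only $d$ facets, and $C$ consists of $z$ and its neighbours. Two stacked vertices are never neighbours when $n>d+1$.

Flips arise geometrically in the following standard way \cite{DRS}. Let $C$ be a facet of $x$ with $d+1$ points, any $d$ of which are affinely independent, and let $A\cup B$ be its Radon partition. No other facet of $x$ contains $A$ or $B$. After a small perturbation with $D_C\ne0$, the facet $C$ is replaced by the sets $C\setminus\{y\}$ with $y\in A$, or by those with $y\in B$, according to the sign of $D_C$. Facets with $d$ points persist.

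We first treat automorphisms that move many vertices.

\begin{lemma}\label{Lflips}
Let $\pi$ be an automorphism of $P$ that moves $\mu\ge n^\eps$ vertices. Then $P$ has $K=\Omega(\mu)$ proper flips $C_1,\dots,C_K$ such that $\pi C_i\ne C_i$, the sets $\partial C_i$ are disjoint, and performing any subset of the flips gives a type.
\end{lemma}

\begin{proof}
In this proof we let the $\hat x_i$ be arbitrary nonzero vectors generating a pointed cone. A linear map and a positive rescaling bring them back to the form $(x_i,1)$. Starting from a generic realization of $P$, we construct inductively flips $C_1,\dots,C_j$, vertices $a_1,\dots,a_j$ and a configuration $x$ such that:
\begin{enumerate}
\item any $d$ of the vectors are independent, and $D_C(x)=0$ only for $C=C_1,\dots,C_j$;
\item $C_1,\dots,C_j$ are proper flips of $P$, and the facets of $x$ are these sets together with the facets of $P$ that are not old facets of any $C_i$;
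\item $a_i\in C_i$, $\pi a_i\notin C_i$, and $a_i\notin C_1\cup\dots\cup C_{i-1}$.
\end{enumerate}

Call a moved vertex \emph{eligible} if it is stacked or has no moved stacked neighbour. There are at least $\mu/(d+1)$ eligible vertices. Call a vertex \emph{blocked} if it lies in a facet of $x$ that is equal or adjacent to some $C_i$. There are $O(j)$ blocked vertices. So for $\Omega(\mu)$ steps we can pick an eligible vertex $a$ that is not blocked. Let $b=\pi a$.

Let $Q$ be the cone generated by the vectors other than $\hat x_a$. By (1), $\hat x_a$ lies in an open cell $U$ of the arrangement of facet hyperplanes of $Q$. The facets of $x$ do not change when $\hat x_a$ moves in $U$. The closure of $U$ is a pointed cone, so its facet hyperplanes have no common nonzero vector. Hence one of them is spanned by a facet $W$ of $Q$ with $b\notin W$.

If $a$ is stacked, we choose $W$ more carefully. In this case $\hat x_a$ is beyond a single facet $G$ of $Q$, formed by the neighbours of $a$. Since $b$ is also stacked, $b\notin G$. The $d$ facets of $Q$ adjacent to $G$ are simplices, because $a$ is not blocked. They do not all contain $b$, since $Q$ is not a simplicial cone. We take $W$ to be one that avoids $b$. Its hyperplane bounds $U$ near the ridge $G\cap W$.

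Now move $\hat x_a$ to a generic point of the facet of $U$ given by $W$. It stays strictly beneath some facet of $Q$, since at least two facets of $x$ avoid $a$. Thus the configuration remains pointed.

We claim that $W$ is not one of the $C_i$. Otherwise $\hat x_a$ was beneath $W$, and its new position is in the hyperplane of $W$ but outside $Q$. It is then beyond a facet of $Q$ adjacent to $W$, and was so before the move. The common ridge of these two facets, together with $a$, was therefore a facet of $x$ adjacent to $C_i$. But $a$ is not blocked.

Hence $|W|=d$. Put $a_{j+1}=a$ and $C_{j+1}=W\cup\{a\}$. Then (1) and (3) hold. The set $C_{j+1}$ is a facet of the new configuration, and the old configuration had one of its two triangulations in its place. So $C_{j+1}$ is a flip of $P$, and it remains to check that it is proper. If not, it consists of a stacked vertex $z$ and its neighbours, and $z$ is moved because $\pi C_{j+1}\ne C_{j+1}$. As $a\in C_{j+1}$ is eligible, this forces $a=z$ and $W=G$, contrary to the choice of $W$.

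At the end the $C_i$ are distinct facets of one configuration, so by (1) no two of them share $d$ points. By (3), $D_{C_i}$ does not depend on $\hat x_{a_l}$ for $l>i$, and by (1) it has nonzero gradient in $\hat x_{a_i}$. Small perturbations therefore give $D_{C_1},\dots,D_{C_K}$ any prescribed signs. This realizes every subset of the flips.
\end{proof}

The next lemma says that such flips can be detected locally. Write $\widehat C=\pi^{-1}C\cup C\cup\pi C$. Let $I$ be a set of flips from Lemma \ref{Lflips}, and suppose that there is a set $Z$ with
\begin{equation}\label{sun}
 \widehat C\cap\widehat{C'}=Z\qquad\text{for all distinct }C,C'\in I.
\end{equation}
Let $P'$ be the type obtained by performing the flips in $I$. For a set $\sigma$ of $d-2$ labels, let $\deg_P\sigma$ be the number of facets of $P$ containing $\sigma$. We say that $\sigma$ is \emph{marked} if
\[
 \sigma\subseteq Z,\qquad\text{or}\qquad\pi\sigma\subseteq Z,\qquad\text{or}\qquad\deg_{P'}\sigma\ne\deg_{P'}\pi\sigma.
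\]

\begin{lemma}\label{Ldetect}
Let $F$ and $G$ be adjacent facets of $P$ whose common ridge $R$ has at most one marked subset. If $G$ or $\pi G$ is an old facet of $C\in I$, then so is $F$ or $\pi F$.
\end{lemma}

\begin{proof}
Let $C=A\cup B$, and suppose that neither $F$ nor $\pi F$ is an old facet of $C$. The flip $C$ changes the degree of $\sigma$ by an amount $\delta(\sigma)$, which is $0$ unless $\sigma\subset C$. If $\sigma\subset C$, then
\[
 \delta(\sigma)=|A\setminus\sigma|-|B\setminus\sigma|,
\]
and this is odd because $|C\setminus\sigma|=3$.

Let $\sigma\subset R$ be unmarked. One of $\sigma$ and $\pi\sigma$ lies in $C$, so both lie in $\widehat C$. Neither lies in $Z$, so by \eqref{sun} no other flip affects their degrees. Since $\deg_P\sigma=\deg_P\pi\sigma$, we obtain $\delta(\sigma)=\delta(\pi\sigma)$. One of these numbers is odd, so both sets lie in $C$, and
\begin{equation}\label{same}
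 |A\cap\sigma|=|A\cap\pi\sigma|.
\end{equation}

There are at least $d-2\ge2$ unmarked subsets of $R$. Hence both $R$ and $\pi R$ lie in $C$. A ridge inside $C$ misses an element of $B$, and so lies in an old facet. For $R$ and $\pi R$ these old facets must be $G$ and $\pi G$. Since each of the two ridges lies in only one old facet, each misses exactly one element of $A$. Thus $|A\cap R|=|A\cap\pi R|$.

Comparing with \eqref{same}, we see that $y\in A\Leftrightarrow\pi y\in A$ whenever $y\in R$ and $R\setminus\{y\}$ is unmarked. This covers all but at most one $y\in R$, and the last one follows by counting. The vertex of $G\setminus R$ and its image both belong to $A$. Hence $\pi A=A$. But $C$ is the union of the facets containing $A$, so $\pi C=C$, a contradiction.
\end{proof}

\begin{lemma}\label{Llarge}
There is $c_1>0$ such that at most $\exp(-n^{c_1})|\Gamma_n|$ types have an automorphism moving at least $n^\eps$ vertices.
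\end{lemma}

\begin{proof}
For each such type $P$, fix such an automorphism $\pi$ and flips as in Lemma \ref{Lflips}. Let $k=\lfloor n^{\eps/(12d+16)}\rfloor$. The sets $\widehat C_i$ have at most $3d+3$ elements, and each arises from $O(1)$ flips. The sunflower lemma \cite{ERa} says that more than $t!\,(w-1)^t$ distinct sets of size at most $t$ include $w$ sets whose pairwise intersections all coincide. It gives $k^4$ flips satisfying \eqref{sun}. We perform any $k$ of them. This gives at least $k^{3k}$ choices of $I$, each producing a type $P'$.

We bound the number of pairs $(P,I)$ that produce a given $P'$ by reconstructing them. Suppose that we are told $Z$, a facet $F_0$ of $P$, the restriction of $\pi$ to $F_0$, and the flips in $I$ (at most two) that have $F_0$ or $\pi F_0$ as an old facet. There are $n^{O(1)}$ possibilities for these data.

We explore the facets of $P$, starting from $F_0$. At each stage we know $\pi$ on the explored facets. We also know every flip in $I$ that has an explored facet, or the image of one, as an old facet. Let $X$ be the type obtained from $P'$ by undoing the known flips. The explored facets and their images are facets of $X$.

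Choose, by a fixed rule, an explored facet $F$ and a ridge $R\subset F$ that has not yet been treated. Let $G$ be the other facet of $P$ at $R$. We can determine which subsets of $R$ are marked. If at most one is, then by Lemma \ref{Ldetect} neither $G$ nor $\pi G$ is an old facet of an unknown flip. They are then the other facets of $X$ at $R$ and at $\pi R$, so we find $G$ and extend $\pi$ to it.

If two or more subsets of $R$ are marked, we ask for the unknown flips, if any, that have $G$ or $\pi G$ as an old facet. We undo them and continue as before. Such a question has $O(1)$ possible answers. Indeed, if $G$ is an old facet of an unknown flip $C$, then the other facet of $X$ at $R$ is a new facet of $C$. Since the flip is proper, $C$ is the union of this facet and one of its $d$ neighbours in $X$. The same holds at $\pi R$.

Every marked set lies in $Z$, in $\pi^{-1}Z$, or in $\widehat C$ for some $C\in I$. So there are $O(k)$ marked sets. A ridge is the union of any two of its subsets of size $d-2$, so we ask $O(k^2)$ questions. At most $k$ answers are nonempty. Hence there are at most $(O(k^2))^k$ sequences of answers, and each determines $P$ and $I$.

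By double counting, the proportion of types in question is at most
\[
 n^{O(1)}\bigl(O(k^2)\bigr)^kk^{-3k}\le e^{-k}.\qedhere
\]
\end{proof}

When $\pi$ moves few vertices, Lemma \ref{Lflips} is of no use, and we need a global count. We begin with a variant of Warren's bound \cite{Wa}, proved by the usual perturbation argument.

\begin{lemma}\label{Lcomp}
Let $\cL_1$ and $\cL_2$ be finite sets of nonzero polynomials of bounded degree on $\R^N$, and suppose that those in $\cL_1$ depend only on the first $N_1$ variables. The set where none of the polynomials vanishes has at most
\[
 e^{O(N)}(2|\cL_1|+1)^{N_1}\sum_{j\le N}\binom{2|\cL_2|}{j}
\]
connected components.
\end{lemma}

\begin{proof}
Take any finite collection of components and a point in each. For each polynomial $f$ choose $\eta_f>0$ smaller than $|f|$ at all these points. A polynomial map into a space of higher dimension has an image of measure zero. So for a generic choice, no point lies on more than $N$ of the hypersurfaces $\{f=\pm\eta_f\}$, or on more than $N_1$ of those from $\cL_1$.

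For a chosen component $Y$, the set $Y^*=\{y\in Y:|f(y)|\ge\eta_f\text{ for all }f\}$ is nonempty and closed. Take $y\in Y^*$ on as many of the hypersurfaces as possible, and let $W$ be the component containing $y$ of their intersection. By maximality, all the other inequalities are strict on $W\cap Y^*$. Thus $W\cap Y^*$ is open and closed in $W$, and $W\subseteq Y$.

So $Y$ is determined by a set of hypersurfaces and a component of their intersection. By Milnor's theorem \cite{Mi}, a real algebraic set in $\R^N$ defined by equations of degree at most $D$ has at most $D(2D-1)^{N-1}$ components.
\end{proof}

Call $C$ a \emph{wall} of the type $P$ if there is a limit of realizations of $P$ at which $D_C$ is the only vanishing determinant and $C$ is a facet. A wall is a flip of $P$, and if it is proper then $P\sd\partial C$ is a type. Given a set $E$ of pairs of labels, we say that $P$ is \emph{$E$-pinned} if at most $\sqrt n$ of its walls contain no pair from $E$. The proof of the next lemma uses random sampling in the manner of Clarkson and Shor \cite{CS}, and the reweighting method of Chazelle and Welzl \cite{CW}.

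\begin{lemma}\label{Lpinned}
Uniformly for $|E|\le n^\eps$, the number of $E$-pinned types is at most $n^{(d(m-1)+1/2+o(1))n}$.
\end{lemma}

\begin{proof}
For each $E$-pinned type $P$, fix a realization $x$ with algebraically independent coordinates. We attach to $P$ a \emph{record} with four entries. The record will determine lists $\cL_1$ and $\cL_2$ of polynomials that do not vanish at $x$, and $P$ will be determined by the record and the component containing $x$ in Lemma \ref{Lcomp}.

\emph{Step 1: a sample.} The first entry is a set $S\subseteq[n]$ with $d+2\le|S|\le3n^{1-\eps}$. We require that $S$ contains all pairs in $E$, and that every open halfspace containing more than $n^{2\eps}$ of the points contains a point of $S$. To find $S$, select each label with probability $n^{-\eps}$ and add the labels used by $E$. This works with positive probability, since halfspaces cut out only $O(n^d)$ subsets. There are at most $2^n$ choices for $S$.

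For a $d$-set $G\subseteq S$, let $h_G$ be the linear form $\det((\hat x_i)_{i\in G},\,\cdot\,)$ on $\R^{d+1}$. Let $\cL_1$ consist of the $D_C$ with $C\subseteq S$ and the determinants of all $(d+1)$-tuples of forms $h_G$, omitting those that vanish identically. These are $n^{O(1)}$ polynomials of bounded degree in $d|S|$ variables. The second entry is the list of their signs at $x$. By Lemma \ref{Lcomp} it has $n^{o(n)}$ possible values.

The signs determine the set $\cH$ of facets of the subconfiguration $(x_i)_{i\in S}$. We orient each $h_G$, $G\in\cH$, so that it is nonpositive on this subconfiguration. The signs also determine the oriented matroid of these forms, and hence the face lattice of the arrangement of their kernels and of each subarrangement \cite{OM}.

\emph{Step 2: confining the other points.} A \emph{ray} is a nonzero vector $u=\pm h_{G_1}\times\dots\times h_{G_d}$ with all $G_i\in\cH$. Here the cross product is defined by
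\begin{equation}\label{cross}
 h(h_{G_1}\times\dots\times h_{G_d})=\det(h,h_{G_1},\dots,h_{G_d}).
\end{equation}
A \emph{cell} is a cone spanned by $d+1$ independent rays. There are $n^{O(1)}$ cells. We say that $G\in\cH$ \emph{crosses} a cell if $h_G$ is positive on one of its rays and negative on another. By \eqref{cross}, this is determined by the record.

Given positive weights on $\cH$, there is a triangulation of $\R^{d+1}$ into $O((n\log n)^d)$ cells, each crossed by at most $1/n$ of the total weight. To see this, draw $O(n\log n)$ members of $\cH$ independently, with probabilities proportional to the weights. By a union bound, with positive probability every cell crossed by more than $1/n$ of the weight is crossed by a drawn member. Add $d+1$ members with independent forms, and take a pulling triangulation of the resulting arrangement. An arrangement of $t$ hyperplanes through $0$ has $O(t^d)$ maximal chains of faces, which gives the bound on the number of cells. Taking the first suitable subarrangement in a fixed order, we make the triangulation a function of the weights and the first two entries.

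Start with all weights equal to $1$, and go through the labels $v\notin S$ in increasing order. For each $v$, take the triangulation for the current weights, and let $\tau_v$ be the cell containing $\hat x_v$. By algebraic independence, $\hat x_v$ is in its interior. Then double the weight of every $G$ that crosses $\tau_v$. The third entry is the sequence of cells $\tau_v$. It has at most $n^{(d+o(1))n}$ possible values.

The final total weight is at most $(1+1/n)^n|\cH|$. Hence each $G$ crosses only $O(\log n)$ of the cells $\tau_v$. Put
\[
 L(G)=G\cup\{v\notin S: h_G(u)>0\text{ for some ray }u\text{ of }\tau_v\}.
\]
If $v\in L(G)\setminus G$, then either $G$ crosses $\tau_v$ or $h_G(\hat x_v)>0$. By the choice of $S$,
\begin{equation}\label{Lsize}
 |L(G)|=O(n^{2\eps}).
\end{equation}

\emph{Step 3: the second list.} For $e\in E$, let $K_e$ be the cone of linear forms that vanish on $\hat x_i$ for $i\in e$ and are nonpositive on $\hat x_i$ for $i\in S$. If $e$ is not an edge of the subconfiguration, then $K_e=\{0\}$. Otherwise $K_e$ is a cone over a simple $(d-2)$-polytope, and its extreme rays are spanned by the $h_G$ with $e\subset G\in\cH$. By the upper bound theorem, applied to the link of $e$, there are $O(n^{m-1})$ of them. So a pulling triangulation of $K_e$ has $O(n^{m-1})$ maximal cones. For each such cone $T$, let $L(T)$ be the union of $L(G)$ over its $d-1$ generators $h_G$.

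The fourth entry is the set of walls of $P$ that contain no pair from $E$. It has $n^{O(\sqrt n)}$ possible values. Let $\cL_2$ consist of the following polynomials:
\begin{enumerate}
\item for each $v\notin S$, the determinant of the rays of $\tau_v$, and the $d+1$ determinants obtained by replacing one ray by $\hat x_v$;
\item the $D_C$ with $C\subseteq L(T)$ for some $e$ and $T$;
\item the $D_C$ with $C$ in the fourth entry.
\end{enumerate}
In (1) the rays are regarded as polynomial functions of the configuration. All these polynomials have bounded degree and are nonzero at $x$. By \eqref{Lsize},
\begin{equation}\label{L2}
 |\cL_2|=O\bigl(n^{m-1+(2d+3)\eps}\bigr).
\end{equation}

\emph{Step 4: the type is determined.} Let $Y\subseteq\R^{dn}$ be the component containing $x$ of the set where no polynomial in $\cL_1\cup\cL_2$ vanishes. Let $y\in Y$, and evaluate all forms and rays at $y$. The subconfiguration indexed by $S$ has the same facets as at $x$, so the triangulations of the cones $K_e$ remain valid. The signs of all $h_G(u)$ are the same as at $x$, by \eqref{cross}. By (1) and Cramer's rule, $\hat y_v$ is in the interior of $\tau_v$. Consequently
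\begin{equation}\label{neg}
 h_G(\hat y_i)<0\qquad\text{for all }G\in\cH\text{ and }i\notin L(G).
\end{equation}

Suppose that a facet $C$ of $y$ has $d+1$ points and contains some $e\in E$. Its supporting form belongs to $K_e$, so it is a nonzero nonnegative combination of the generators of some $T$. By \eqref{neg}, $C\subseteq L(T)$. Then $D_C\in\cL_2$ and $D_C(y)=0$, which is impossible. Together with (3), this shows that no wall of $P$ is a facet of any $y\in Y$.

Now let $x'\in Y$ be generic. The $D_C$ are distinct irreducible polynomials, so a generic polygonal path from $x$ to $x'$ in $Y$ meets their zero sets finitely often and one at a time. The facets can change only when the vanishing $D_C$ has $C$ as a facet. The first time this happens, $C$ is a wall of $P$. So it never happens, and $x'$ realizes $P$.

Hence $P$ is determined by its record and by $Y$. There are at most $n^{(d+o(1))n}$ records. By Lemma \ref{Lcomp} and \eqref{L2}, each has at most
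\[
 n^{o(n)}\bigl(n^{m-2+(2d+3)\eps}\bigr)^{dn}=n^{(d(m-2)+1/2+o(1))n}
\]
components. Multiplying the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tlow}]
By polarity it suffices to construct simple polytopes with $n$ labelled facets. Let $g=\lceil\log^2n\rceil$, $q=\lceil n/\log^3n\rceil$ and $t=gq$. Let $\Pi_0$ be the product of a convex $t$-gon, $m-1$ convex $g$-gons and, if $d$ is odd, a segment.

Replace each corner $p$ of each $g$-gon by $q$ points $p+\rho\xi_{p,1},\dots,p+\rho\xi_{p,q}$. We choose the vectors $\xi_{p,i}$ generically, subject to the open condition that the result is a convex $gq$-gon for all small $\rho>0$. The new product $\Pi$ is simple and has $r=O(n/\log n)$ facets, which we label $1,\dots,r$. Each vertex $y$ of $\Pi_0$ has become a cluster $y+\rho\,\Xi_y$ of $\kappa=q^{m-1}$ vertices of $\Pi$, where $\Xi_y$ does not depend on $\rho$. An edge of $\Pi$ lies within a cluster or joins the clusters of neighbouring vertices.

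Number the corners of the $t$-gon and of the first $g$-gon cyclically from $0$. Choose $n-r$ vertices of $\Pi_0$, called \emph{centres}, whose positions in these two polygons are distinct pairs $(4i,4j)$ with $1\le i\le t/4-1$ and $1\le j\le g/4-1$. This is possible because $tg/n\to\infty$. The \emph{territory} of a centre is the union of its cluster and the clusters of its $d$ neighbours. Distinct territories are disjoint and are not joined by edges. They avoid position $0$ in both polygons, so every facet of $\Pi$ has a vertex outside all territories.

Let $w$ be a centre with neighbours $y_1,\dots,y_d$, and let $\lambda_0,\dots,\lambda_d$ be the barycentric coordinates with respect to $w,y_1,\dots,y_d$. Then $\lambda_0<0$ at every other vertex of $\Pi_0$. Indeed, such a vertex is joined to $w$ by an edge path on which $\lambda_0$ strictly increases, and this path passes through some $y_i$. The linear part $\ell$ of $\lambda_0$ is nonzero on the plane of each polygon. By genericity it is injective on each $\Xi_y$.

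For $\theta\in\R^d$, put $f_\theta=\lambda_0-\rho\sum_{i=1}^d\theta_i\lambda_i$. For $\xi\in\Xi_{y_i}$,
\[
 f_\theta(y_i+\rho\xi)=\rho\bigl(\ell(\xi)-\theta_i\bigr)+O(\rho^2)\qquad\text{as }\rho\to0.
\]
For small $\rho$, $f_\theta$ is positive on the cluster of $w$ and negative on all vertices outside its territory. Letting each $\theta_i$ range over $\kappa$ values that interlace $\ell(\Xi_{y_i})$, we obtain $\kappa^d$ halfspaces $\{f_\theta\le0\}$. They cut off distinct nonempty subsets of the territory.

Intersect $\Pi$ with one such halfspace for each centre, perturbed slightly so that the result is simple. Assign the labels $r+1,\dots,n$ to the centres in any order. Every old facet survives. For each centre, some edge of $\Pi$ joins a vertex cut off from its territory to a surviving vertex, and no other cut meets that edge. This gives a vertex lying on the new facet and on $d-1$ old ones. So there are exactly $n$ facets.

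The labelled type determines which vertices of $\Pi$ survive. Through the edges just described, it also determines the label assigned to each centre. Therefore
\[
 |\Gamma_n|\ge(n-r)!\,\kappa^{d(n-r)}=n^{(d(m-1)+1-o(1))n}.\qedhere
\]
\end{proof}

\begin{lemma}\label{Lsmall}
At most $\exp(-n^{2\eps})|\Gamma_n|$ types have a nontrivial automorphism moving fewer than $n^\eps$ vertices.
\end{lemma}

\begin{proof}
Fix a nontrivial permutation $\pi$ moving fewer than $n^\eps$ labels. Let $E=\{\{a,\pi a\}:\pi a\ne a\}$ and $k=\lceil n^{2\eps}\rceil$. By Lemma \ref{Lpinned} and Theorem \ref{Tlow}, the number of types within $k$ flips of an $E$-pinned type is at most
\begin{equation}\label{near}
 n^{O(k)}\,n^{(d(m-1)+1/2+o(1))n}\le n^{-n/3}|\Gamma_n|.
\end{equation}

Let $P$ be any other type with $\pi P=P$. We perform $k$ proper flips $C_1,\dots,C_k$ in succession, each a wall of the current type $X$. Since $X$ is not $E$-pinned, at step $j$ it has more than $\sqrt n$ walls containing no pair from $E$.

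We discard those that share $d$ labels with one of the sets $C_l$, $\pi C_l$, $\pi^{-1}C_l$, $l<j$. A wall containing a given $d$-set is the union of two adjacent facets, one of which shares at least $d-1$ labels with that set. So only $O(k)$ walls are discarded.

Let $C$ be a remaining wall. Its old facets belong to $P$, since every facet of $X$ outside $P$ lies in some $C_l$. If $\pi C=C$, then $C$ has no moved vertex, because it contains no pair from $E$. This contradicts Remark \ref{Rflag}, so $\pi C\ne C$. If $C$ is not proper, then its old facets form the whole star of a vertex $z$ in $P$. Thus $C$ consists of $z$ and its neighbours in $P$, and $z$ is moved. There are fewer than $n^\eps$ such walls, and we discard them too. At least $\sqrt n/2$ choices remain at every step.

Let $P'$ be the final type. Since $\pi P=P$, the set $\Delta=P'\sd\pi P'$ is the symmetric difference of the $2k$ sets $\partial C_j$ and $\partial(\pi C_j)$. By construction, a $d$-subset of $C_j$ lies in no $C_l$ or $\pi C_l$ with $l\ne j$, and at most one lies in $\pi C_j$. Hence each $C_j$ is the union of two members of $\Delta$. As $|\Delta|\le2(d+1)k$, a given $P'$ arises from at most $(2(d+1)k)^{2k}$ sequences of flips, and each sequence determines $P$. The number of such types $P$ is therefore at most
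\begin{equation}\label{far}
 \Bigl(\frac{8(d+1)^2k^2}{\sqrt n}\Bigr)^k|\Gamma_n|\le n^{-k/4}|\Gamma_n|.
\end{equation}
Summing \eqref{near} and \eqref{far} over the at most $n^{2n^\eps}$ choices of $\pi$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
By Lemmas \ref{Llarge} and \ref{Lsmall}, there is $c_2>0$ such that at most $\exp(-n^{c_2})|\Gamma_n|$ labelled types are symmetric. By Remark \ref{Rflag}, every unlabelled type has between $n!/n^d$ and $n!$ labellings. Hence $u_n\ge|\Gamma_n|/n!$, and the number of symmetric unlabelled types is at most
\[
 n^d\exp(-n^{c_2})\frac{|\Gamma_n|}{n!}\le\exp(-n^{c_2/2})\,u_n.
\]
This proves the first assertion with $c=c_2/2$. An asymmetric type has exactly $n!$ labellings, and \eqref{ratio} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} N. Alon, The number of polytopes, configurations and real matroids. \emph{Mathematika} \textbf{33} (1986), 62--71.

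\bibitem{BW} E. A. Bender and N. C. Wormald, Almost all convex polyhedra are asymmetric. \emph{Canad. J. Math.} \textbf{37} (1985), 854--871.

\bibitem{OM} A. Bj\"orner, M. Las Vergnas, B. Sturmfels, N. White and G. M. Ziegler, \emph{Oriented Matroids}. 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{BM} R. Blind and P. Mani-Levitska, Puzzles and polytope isomorphisms. \emph{Aequationes Math.} \textbf{34} (1987), 287--297.

\bibitem{BEK} J. Bokowski, G. Ewald and P. Kleinschmidt, On combinatorial and affine automorphisms of polytopes. \emph{Israel J. Math.} \textbf{47} (1984), 123--130.

\bibitem{CW} B. Chazelle and E. Welzl, Quasi-optimal range searching in spaces of finite VC-dimension. \emph{Discrete Comput. Geom.} \textbf{4} (1989), 467--489.

\bibitem{CS} K. L. Clarkson and P. W. Shor, Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} \textbf{4} (1989), 387--421.

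\bibitem{DRS} J. A. De Loera, J. Rambau and F. Santos, \emph{Triangulations}. Springer, 2010.

\bibitem{ERa} P. Erd\H os and R. Rado, Intersection theorems for systems of sets. \emph{J. London Math. Soc.} \textbf{35} (1960), 85--90.

\bibitem{ERe} P. Erd\H os and A. R\'enyi, Asymmetric graphs. \emph{Acta Math. Acad. Sci. Hungar.} \textbf{14} (1963), 295--315.

\bibitem{GP} J. E. Goodman and R. Pollack, Upper bounds for configurations and polytopes in $\R^d$. \emph{Discrete Comput. Geom.} \textbf{1} (1986), 219--227.

\bibitem{Gr} B. Gr\"unbaum, \emph{Convex Polytopes}. 2nd ed., Springer, 2003.

\bibitem{Ka} G. Kalai, A simple way to tell a simple polytope from its graph. \emph{J. Combin. Theory Ser. A} \textbf{49} (1988), 381--383.

\bibitem{McM} P. McMullen, The maximum numbers of faces of a convex polytope. \emph{Mathematika} \textbf{17} (1970), 179--184.

\bibitem{Mi} J. Milnor, On the Betti numbers of real varieties. \emph{Proc. Amer. Math. Soc.} \textbf{15} (1964), 275--280.

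\bibitem{Pa} A. Padrol, Many neighborly polytopes and oriented matroids. \emph{Discrete Comput. Geom.} \textbf{50} (2013), 865--902.

\bibitem{PPS} A. Padrol, E. Philippe and F. Santos, Many regular triangulations and many polytopes. \emph{Math. Ann.} \textbf{389} (2024); arXiv:2207.01985.

\bibitem{RW} L. B. Richmond and N. C. Wormald, Almost all maps are asymmetric. \emph{J. Combin. Theory Ser. B} \textbf{63} (1995), 1--7.

\bibitem{Sh} I. Shemer, Neighborly polytopes. \emph{Israel J. Math.} \textbf{43} (1982), 291--314.

\bibitem{Tu} W. T. Tutte, On the enumeration of convex polyhedra. \emph{J. Combin. Theory Ser. B} \textbf{28} (1980), 105--126.

\bibitem{Wa} H. E. Warren, Lower bounds for approximation by nonlinear manifolds. \emph{Trans. Amer. Math. Soc.} \textbf{133} (1968), 167--178.

\end{thebibliography}

\end{document}
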